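\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\ms}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Mode Locking for Circle Maps with Breaks]{Boshernitzan's Condition and
the Complete Devil's Staircase for Circle Maps with Breaks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{37E10, 37E45, 37C45}

\begin{abstract}
We study mode locking for circle homeomorphisms with breaks. If $\log f'$ has
bounded variation and at least one jump, then the parameters $t$ for which
$f+t$ has irrational rotation number form a set of Hausdorff dimension less
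than one. Nothing is assumed about the number of jumps or their sum. The proof
rests on a separation condition of Boshernitzan type.

As consequences, almost every piecewise affine circle homeomorphism with any
given number of breaks is Morse--Smale, every singular dilation torus has a
closed leaf in almost every direction, and internal waves in any convex polygon
other than an upright rectangle are mode locked at almost every frequency.
\end{abstract}

\maketitle

\section{Introduction}\label{Introduction}

We ask how often a circle homeomorphism with a corner in its graph can fail to
have a periodic orbit.

To fix the setting, let $f:\R\longrightarrow\R$ be an increasing homeomorphism
with $f(x+1)=f(x)+1$. We do not distinguish between $f$ and the circle
homeomorphism that it induces. Its rotation number is
$\rot(f)=\lim_{n\to\infty}f^n(x)/n$. The function $t\mapsto\rot(f+t)$ is
continuous and non-decreasing, and typically it has a plateau at every rational
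height. This ``devil's staircase'' is called complete if
$$K(f):=\{t\in[0,1]:\rot(f+t)\notin\Q\}$$
has Lebesgue measure zero.

\begin{definition}
The map $f$ belongs to the Denjoy class if it is absolutely continuous and
$\log f'$ agrees almost everywhere with a function of bounded variation on the
circle. A break of $f$ is a point at which the one-sided limits of this function
differ.
\end{definition}

The size of $K(f)$ has been studied in three situations.

\smallskip

For smooth diffeomorphisms, $K(f)$ has positive measure by the work of Arnold
\cite{Arn} and Herman \cite{Her1}.

\smallskip

A vanishing derivative changes this. Boyd proved completeness for maps with a
flat piece \cite{Boyd}, and \'Swi\c{a}tek proved it for critical circle maps
\cite{Swi}. In the critical case, Graczyk and \'Swi\c{a}tek went on to show that
$K(f)$ has Hausdorff dimension less than one \cite{GS}.

\smallskip

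The third situation is that of breaks. Khanin and Vul proved completeness for
maps that are smooth apart from one break \cite{KV}, and Khmelev treated several
breaks \cite{Khm}. To our knowledge, all results of this kind require that the
jumps of $\log f'$ do not add up to zero. This excludes every piecewise affine
map. For these maps, Ghazouani showed by means of Teichm\"uller dynamics that
almost every map with two breaks is Morse--Smale \cite{Gha}. The same has been
conjectured for any number of breaks (see \cite{Gha}), and we know of no proof
for three or more.

The difficulty is that jumps of opposite sign cancel when the breaks lie on one
orbit. A piecewise affine map can then be Lipschitz conjugate to an irrational
rotation \cite[Chapter~VI]{Her2}. With many breaks, different pairs may cancel
approximately at different scales.

\smallskip

We show that a single break always suffices. Here and below, $\dim_H$ denotes
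Hausdorff dimension.

\begin{theorem}\label{main}
Let $f$ belong to the Denjoy class and have at least one break. Then
$\dim_H K(f)<1$. In particular, $f+t$ has a periodic orbit for almost every $t$.
\end{theorem}

The theorem allows infinitely many breaks and needs no second derivative. The
bound on the dimension appears to be new even for piecewise affine maps with two
breaks.

The idea of the proof comes from the work of Damanik and Lenz on cocycles over
subshifts \cite{DL}. They use Boshernitzan's condition (B) \cite{Bosh}, which
says that, for a sequence of lengths $n$, every word of length $n$ has frequency
at least $c/n$. At such a length, a defect in one word is repeated on a set of
definite measure and cannot be averaged away. For codings of rotations, (B) says
that the orbits of the cutting points are well separated, and Damanik and Lenz
verify it for almost every cutting point. Their conclusion is that certain
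Schr\"odinger operators have spectrum of measure zero.

In our problem, $K(f)$ takes the place of the spectrum and the defect is a
break. There are two steps. First, we show that each scale at which the orbit of
one break is separated from the other breaks makes the invariant measure more
singular by a definite factor. If there are many such scales, then $t$ lies
within $q^{-2-a}$ of the plateau of a rational $p/q$, for some fixed $a>0$.
Second, we show that the parameters with few such scales form a set of dimension
less than one. Here the argument of \cite{DL} is not available, because the
rotation number and the cutting points are both singular functions of $t$.

Some ingredients are classical. Detecting singularity of the invariant measure
through the jumps of $\log(f^{q})'$ goes back to Herman \cite{Her2}; see also
\cite{DK,Lio}. Lower bounds for the growth of the rotation number in a family
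appear in \cite{Her1,Tsu}. Excluding short connections by varying a parameter is
familiar from \cite{Bosh,KMS}.

\medskip

The proof works for general monotone families (Theorem~\ref{general}), and we
give three applications. A piecewise affine circle homeomorphism is called
Morse--Smale if it has periodic orbits, and all of them avoid the breaks and are
hyperbolic.

\begin{theorem}\label{affine}
Let $f$ be a piecewise affine circle homeomorphism that is not a rotation. Then
$f+t$ is Morse--Smale for all $t$ outside a set of Hausdorff dimension less than
one. Consequently, for every $d\geq2$, Lebesgue almost every piecewise affine
circle homeomorphism with $d$ breaks is Morse--Smale.
\end{theorem}

For dilation surfaces, the directions of closed geodesics are known to be dense
\cite{BGT}. In genus one we obtain full measure on each individual surface. The
definitions are recalled in Section~\ref{Affine}.

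\begin{theorem}\label{tori}
On every dilation torus with at least one singular point, almost every
directional foliation has a closed leaf.
\end{theorem}

\begin{remark}{\rm
The corresponding conjectures for affine interval exchanges and dilation
surfaces of higher genus are not settled here. Our proof uses Denjoy's
inequality and the rotation number.}
\end{remark}

Finally, internal waves in a stratified fluid travel along lines of slope
$\pm t$, where $t>0$ is a smooth, strictly monotone function of the forcing
frequency. Let the container be a convex polygon $\Omega$. Let $\gamma_t^\pm$
exchange the two points of $\partial\Omega$ on each line of slope $\pm t$. The
rays are described by the chess billiard map $\gamma_t^+\circ\gamma_t^-$, whose
attracting periodic orbits are the wave attractors of Maas and Lam \cite{ML}.
The Morse--Smale property is the standard hypothesis in the analysis of such
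waves \cite{DWZ}. It is known to be typical for rectangular trapezoids
\cite{LBC}.

\begin{theorem}\label{waves}
Let $\Omega$ be a convex polygon that is not a rectangle with horizontal and
vertical sides. Then, for almost every $t>0$, the map
$\gamma_t^+\circ\gamma_t^-$ either fixes a vertex or is Morse--Smale.
\end{theorem}

Section~\ref{Families} introduces monotone families and the parameter scales
attached to them. The two steps of the proof occupy Sections~\ref{Levels} and
\ref{Abundance}, and they are combined in Section~\ref{Proof}. The applications
are treated in Sections~\ref{Affine} and \ref{Application}.

\section{Monotone Families with a Break}\label{Families}

In this section we state the general form of our result. We then determine how
far the parameter must move in order to displace an orbit by a given amount.

\begin{definition}\label{family}
Let $T$ be a compact interval and let $F_t$, $t\in T$, be circle homeomorphisms
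as above. They form a monotone family with a break if there are constants
$C_0\geq1$ and $\sigma>0$, a finite measure space $(Y,\nu)$, and functions
$y(\cdot):T\longrightarrow\R$, depending measurably on $y\in Y$, with the
following properties.
\begin{itemize}
\item[(F1)] For $t<t'$, $x\in\R$ and $y\in Y$,
$$C_0^{-1}\leq\frac{F_{t'}(x)-F_t(x)}{t'-t}\leq C_0,\qquad y(t')\leq y(t),\qquad
\frac{F_{t'}(y(t'))-F_t(y(t))}{t'-t}\geq C_0^{-1}.$$
\item[(F2)] For each $t$ there are a measure $m_t$ with a $1$-periodic density
between $C_0^{-1}$ and $C_0$, and a $1$-periodic function $\varphi_t$ with
$|\varphi_t|\leq C_0$, such that $m_t(F_tI)=\int_Ie^{\varphi_t}\,dm_t$ for every
interval $I$.
\item[(F3)] On the circle, $\varphi_t$ has bounded variation, and its derivative
is the measure $\int_Ys_t(y)\,\delta_{y(t)}\,d\nu(y)$, where $|s_t|\leq1$.
\item[(F4)] There is $b\in Y$ such that, for every $t$, we have
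$|s_t(b)|\,\nu(\{b\})\geq\sigma$ and $y(t)-b(t)\notin\Z$ for $\nu$-almost every
$y\neq b$.
\end{itemize}
\end{definition}

\begin{theorem}\label{general}
For a monotone family with a break, $K:=\{t\in T:\rot(F_t)\notin\Q\}$ satisfies
$\dim_HK<1$.
\end{theorem}

We fix such a family until the end of Section~\ref{Proof} and put $V:=\nu(Y)$.
The letters $C$ and $c$ denote positive constants that depend only on the family
and may change from line to line.

We extend the family to $t\in\R$ by $F_t:=F_{t_0}+t-t_0$ and $y(t):=y(t_0)$,
where $t_0$ is the point of $T$ closest to $t$. This preserves (F1). A
\textit{track} is either a constant function on $\R$ or one of the functions
$y(\cdot)$. By (F1), every track $x$ is non-increasing and satisfies
\begin{equation}\label{track}
C_0^{-1}(t'-t)\leq F_{t'}(x(t'))-F_t(x(t))\leq C_0(t'-t)\qquad(t<t').
\end{equation}
By (F2), the maps $F_t$ are uniformly bi-Lipschitz. Hence the tracks are
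uniformly Lipschitz.

\smallskip

Let $t\in K$ and $\alpha=\rot(F_t)$. Denote the partial quotients of $\alpha$ by
$a_n$ and its convergents by $p_n/q_n$, with $q_0=1$. Put
$\eta_n:=|q_n\alpha-p_n|$ and $\eta_{-1}:=1$. We use the standard relations
\cite{Khin}
$$\frac1{2q_n}<\eta_{n-1}\leq\frac1{q_n},\qquad 2\eta_{n+2}<\eta_n,\qquad
q_{n+2}\geq2q_n.$$
Any $q_n$ consecutive points of an orbit of the rotation by $\alpha$ cut the
circle into arcs with lengths in $[\eta_{n-1},2\eta_{n-1})$.

In the coordinate defined by $m_t$, the map $F_t$ belongs to the Denjoy class.
Denjoy's theorem and Denjoy's inequality hold in this class
\cite[Chapter~VI]{Her2}. The theorem gives an increasing homeomorphism $g$ of
$\R$ with $g(\theta+1)=g(\theta)+1$ and $F_t(g(\theta))=g(\theta+\alpha)$. Write
$$\ms I:=m_t(g(I)),\qquad
S_j(\theta):=\sum_{i=0}^{j-1}\varphi_t(g(\theta+i\alpha)).$$
Then $\ms\cdot$ is a periodic measure without atoms, and
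\begin{equation}\label{cocycle}
\ms{I+j\alpha}=\int_Ie^{S_j}\,d\ms\cdot.
\end{equation}
Denjoy's inequality states that $|S_{q_n}|\leq V$ outside a countable set. Thus,
for every interval $I$ and $n\geq-1$,
\begin{equation}\label{denjoy}
e^{-V}\ms I\leq\ms{I+\eta_n}\leq e^V\ms I.
\end{equation}

We put $\lambda:=(1+e^{-V})^{-1/4}<1$ and define the parameter scale of level
$n\geq0$ by
$$\tau_n:=\Bigl(\sum_{j=1}^{q_n}
\frac1{\ms{[0,\eta_{n-1}]+j\alpha}}\Bigr)^{-1}.$$
Clearly, $\tau_n\leq C_0$. We display the dependence of these objects on $t$
only when necessary.

\begin{lemma}\label{geometry}
Let $n,r\geq0$ and let $I'$ be an interval of length $\eta_{n-1}$.
\\[1mm]
{\rm (a)} For intervals $J\subset I\subset I'$ and $0\leq j\leq q_n$,
$$e^{-V}\frac{\ms J}{\ms I}\leq\frac{\ms{J+j\alpha}}{\ms{I+j\alpha}}
\leq e^V\frac{\ms J}{\ms I}.$$
{\rm (b)} If $I\subset I'$ is an interval of length $\eta_{n+r-1}$, then
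$\ms I\leq C\lambda^r\ms{I'}$.
\\[1mm]
{\rm (c)} We have
$c/\tau_n\leq\sum_{j=1}^{q_n}\ms{I'+j\alpha}^{-1}\leq C/\tau_n$. Moreover,
$\ms{I'}\geq c\tau_n$ and $\tau_{n+r}\leq C\lambda^r\tau_n$.
\end{lemma}

\begin{proof}
(a) The intervals $I'+i\alpha$, $0\leq i<q_n$, have disjoint interiors modulo
one. Hence $S_j$ oscillates by at most $V$ inside $I'$, and \eqref{cocycle}
applies.

(b) We have $\eta_k>4\eta_{k+4}$. Thus an interval of length $\eta_k$ that
contains an interval $J$ of length $\eta_{k+4}$ also contains one of
$J\pm\eta_{k+4}$. By \eqref{denjoy}, its measure is at least
$\lambda^{-4}\ms J$. Iteration gives the claim.

(c) By \eqref{denjoy}, two intersecting intervals of length $\eta_{n-1}$ have
comparable measures. Let $I''$ be another interval of this length. Modulo one,
each $I'+j\alpha$ meets at least one and at most three of the intervals
$I''+i\alpha$, $1\leq i\leq q_n$, and conversely. Hence the sums formed with
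$I'$ and $I''$ are comparable, which is the first claim. Applying it to
$I'-\alpha$ gives the second. For the third, keep only the first $q_n$ terms in
the sum that defines $\tau_{n+r}$ and use (b).
\end{proof}

The next lemma explains the role of $\tau_n$.

\begin{lemma}\label{motion}
There are $C_1,c_1>0$ with the following property. Let $t\in K$, let $x$ be a
track and let $t'\in\R$. With $g$ and $\alpha$ taken at $t$, define $\theta_j$ by
$$x(t)=g(\theta_0),\qquad F_{t'}^j(x(t'))=g(\theta_j+j\alpha)\quad(j\geq1).$$
Then the following holds for $n,r\geq0$.
\\[1mm]
{\rm (a)} If $\pm(t'-t)\geq C_1\lambda^r\tau_n$, then
$\pm(\theta_j-\theta_0)\geq\eta_{n+r-1}$ for all $j\geq q_n$.
\\[1mm]
{\rm (b)} If $|t'-t|\leq c_1\tau_n$, then
$|\theta_j-\theta_0|\leq\lceil j/q_n\rceil\,\eta_{n-1}$ for all $j\geq1$.
\end{lemma}

\begin{proof}
We treat $h:=t'-t>0$. The other case is symmetric. By (F1) and \eqref{track},
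the sequence $(\theta_j)$ is increasing, and $J_j:=[\theta_{j-1},\theta_j]$
satisfies
$$C_0^{-2}h\leq\ms{J_j+j\alpha}\leq C_0^2h.$$

(a) Let $I=[\theta_0,\theta_0+\eta_{n+r-1}]$ and suppose that
$\theta_{q_n}\in I$. Then Lemma~\ref{geometry} gives
$$1\geq\sum_{j=1}^{q_n}\frac{\ms{J_j}}{\ms I}
\geq ch\sum_{j=1}^{q_n}\frac1{\ms{I+j\alpha}}
\geq\frac{ch}{\lambda^r\tau_n}.$$
This is impossible if $C_1$ is large.

(b) Let $I=[\theta_0,\theta_0+\eta_{n-1}]$. In the same way,
$$\sum_{j=1}^{q_n}\frac{\ms{J_j\cap I}}{\ms I}\leq\frac{Ch}{\tau_n}<1$$
if $c_1$ is small. Hence $\theta_{q_n}\in I$. Now restart after every $q_n$
steps, using the constant track at the point reached.
\end{proof}

For a rational $p/q$, the plateau $\{t\in\R:\rot(F_t)=p/q\}$ is a compact
interval, possibly a single point. We denote the set of its endpoints by
$\partial(p/q)$.

\begin{lemma}\label{plateau}
Every $t\in K$ lies within $C_1\tau_n$ of $\partial(p_n/q_n)$.
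\end{lemma}

\begin{proof}
Apply Lemma~\ref{motion}(a) with $r=0$, the constant track $g(0)$ and
$t'=t+C_1\tau_n$. We obtain
$$F_{t'}^{q_n}(g(0))\geq g(q_n\alpha+\eta_{n-1})\geq g(0)+p_n.$$
Hence $\rot(F_{t'})\geq p_n/q_n$. The reverse inequality holds at
$t-C_1\tau_n$. So the plateau meets the interval between these two parameters,
and it does not contain $t$.
\end{proof}

\section{Boshernitzan Levels}\label{Levels}

In this section we introduce our version of condition (B). We show that
$\tau_N$ is much smaller than $q_N^{-2}$ if the condition holds at many levels
below $N$.

We fix an integer $L\geq1$, to be chosen in Section~\ref{Abundance}. For
$t\in K$ and $y\in Y$, put $\theta_y:=g^{-1}(y(t))$. The distance to $\Z$ is
denoted by $\|\cdot\|$.

\begin{definition}
An element $y\in Y$ is tied at level $n$ if
$$\|\theta_b+k\alpha-\theta_y\|\leq\eta_{n+L}\quad
\text{for some $k$ with $0<|k|<q_n$}.$$
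We call $n$ a Boshernitzan level of $t$ if the set of elements tied at level $n$
has $\nu$-measure at most $\sigma/8$.
\end{definition}

For finitely many breaks, condition (B) for the coding by the breaks asks that
all their orbits be separated from each other. We only ask for separation from
the orbit of $b$, and only for most $y$.

\begin{prop}\label{growth}
There is $a\in(0,1)$, depending only on the family and on $L$, with the
following property. Let $t\in K$ and let $N$ be sufficiently large, depending on
$t$. If $q_N\leq e^{8N}$ and at least half of the levels $1,\ldots,N$ are
Boshernitzan levels of $t$, then $\tau_N\leq q_N^{-2-a}$.
\end{prop}

The proof needs two lemmas. We measure the singularity of $\ms\cdot$ by
$$E_j:=\sum_D\frac{|D|^2}{\ms D},$$
where $D$ runs over the dyadic subintervals of $[0,1]$ of length $2^{-j}$. By
the Cauchy--Schwarz inequality, $E_j$ is non-decreasing in $j$. Also,
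$E_0\geq C_0^{-1}$. For $q_n\geq8$, define $j(n)$ by
$$8/q_n\leq2^{-j(n)}<16/q_n.$$
Note that $j(n+2)\geq j(n)+1$.

\begin{lemma}\label{energy}
If $q_n\geq8$, then $\tau_n\leq16\,q_n^{-2}E_{j(n)}^{-1}\leq Cq_n^{-2}$.
\end{lemma}

\begin{proof}
Modulo one, a dyadic interval $D$ of length $2^{-j(n)}$ contains at least
$|D|q_n/4$ of the intervals in the definition of $\tau_n$. Their measures add up
to at most $\ms D$. By the Cauchy--Schwarz inequality, they contribute at least
$(|D|q_n/4)^2/\ms D$ to $1/\tau_n$. Now sum over $D$.
\end{proof}

The next lemma contains the idea taken from \cite{DL}. At a Boshernitzan level,
the one break $b$ produces a defect of definite relative size in every part of
the circle.

\begin{lemma}\label{defect}
For every $M\geq1$ there are $P\in\N$ and $\varepsilon\in(0,1)$, depending only
on $M$ and $\sigma$, with the following property. If $t\in K$ and $n$ is a
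sufficiently large Boshernitzan level of $t$ with $q_{n+L+1}\leq Mq_n$, then
$$E_{j(n)+P}\geq(1+\varepsilon)E_{j(n)}.$$
\end{lemma}

\begin{proof}
Write $q=q_n$ and $\eta=\eta_{n+L}$. By (F4), for large $n$ we have
\begin{equation}\label{zero}
\nu\{y\neq b:\|\theta_y-\theta_b\|\leq\eta\}\leq\sigma/4.
\end{equation}

\textit{Step 1.} Fix $0\leq k<q$. Let $U^-$ and $U^+$ be the open intervals of
length $\eta$ immediately to the left and to the right of $\theta_b-k\alpha$.
By (F3), the derivative of $S_q$ is
$$\sum_{i=0}^{q-1}\int_Ys_t(y)\,\delta_{\theta_y-i\alpha}\,d\nu(y).$$
The pair $(y,i)=(b,k)$ gives an atom of size at least $\sigma$ between $U^-$ and
$U^+$. Another pair contributes to the closure of $U^-\cup U^+$ only if
$\|\theta_b+(i-k)\alpha-\theta_y\|\leq\eta$. By \eqref{zero}, the pairs with
$i=k$ contribute total variation at most $\sigma/4$. If $i\neq k$, then $y$ is
tied, and there are at most two such $i$ for each $y$ because
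$2\eta<\eta_{n-1}$. So these pairs also contribute at most $\sigma/4$.

It follows that the values of $S_q$ on one of the intervals $U^\pm$ all exceed
its values on the other by at least $\sigma/2$. By \eqref{cocycle}, one of the
ratios
\begin{equation}\label{ratios}
\frac{\ms{U^+}}{\ms{U^-}},\qquad\frac{\ms{U^++q\alpha}}{\ms{U^-+q\alpha}}
\end{equation}
lies outside $(e^{-\sigma/4},e^{\sigma/4})$.

\smallskip

\textit{Step 2.} Let $D$ be a dyadic interval of length $2^{-j(n)}$. Modulo one,
its middle half contains one of the points $\theta_b-k\alpha$, $0\leq k<q$. For
this $k$, all four intervals in \eqref{ratios} lie in $D$. Their length
satisfies
$$\eta>\frac1{2q_{n+L+1}}\geq\frac1{2Mq}>\frac{|D|}{32M}.$$
Normalize both measures on $D$ so that $|D|=\ms D=1$, and cut $D$ into $2^P$
equal intervals $D'$. Then
$$\sum_{D'}\frac{|D'|^2}{\ms{D'}}-1
=\sum_{D'}\frac{(|D'|-\ms{D'})^2}{\ms{D'}}
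\geq\Bigl(\sum_{D'}\bigl||D'|-\ms{D'}\bigr|\Bigr)^2.$$
Suppose that the left-hand side is less than $\varepsilon$. Approximating from
inside and from outside by unions of the $D'$, we find
$$\bigl|\ms J-|J|\bigr|\leq\sqrt\varepsilon+2^{1-P}$$
for every interval $J\subset D$. If $\varepsilon$ is small and $P$ is large in
terms of $M$ and $\sigma$, both ratios in \eqref{ratios} then lie in
$(e^{-\sigma/4},e^{\sigma/4})$. This contradicts Step~1.

Thus subdivision multiplies the contribution of each $D$ to $E_{j(n)}$ by at
least $1+\varepsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{growth}.]
Take $M=e^{32(L+1)}$, and let $P$ and $\varepsilon$ be given by
Lemma~\ref{defect}. We have
$$\sum_{n=1}^{N-L-1}\log\frac{q_{n+L+1}}{q_n}\leq(L+1)\log q_N\leq8(L+1)N.$$
Hence at most $N/4$ of these $n$ satisfy $q_{n+L+1}>Mq_n$, and
Lemma~\ref{defect} applies to at least $N/4-O(1)$ levels $n\leq N-2P$. For large
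$N$, we can select at least $N/(10P)$ of them at mutual distance at least $2P$.
As $j(n+2P)\geq j(n)+P$, this yields
$$E_{j(N)}\geq C_0^{-1}(1+\varepsilon)^{N/(10P)}.$$
Lemma~\ref{energy} and $q_N\leq e^{8N}$ now give the claim with
$a=\log(1+\varepsilon)/(100P)$.
\end{proof}

\section{Abundance of Boshernitzan Levels}\label{Abundance}

In this section we bound the size of the set of parameters with few Boshernitzan
levels. We use the following consequence of H\"older's inequality.

\begin{lemma}\label{cover}
Let $\beta,\beta'>0$. For each large $N$, let $X_N\subset\R$ be covered by
$O(e^{\beta N})$ intervals of total length $O(e^{-\beta'N})$. Then the points
that belong to infinitely many $X_N$ form a set of Hausdorff dimension at most
$\beta/(\beta+\beta')$.
\end{lemma}

\begin{proof}
For $s\in(0,1)$, the sum of the $s$-th powers of the lengths is
$O(e^{((1-s)\beta-s\beta')N})$. This is summable in $N$ if
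$s>\beta/(\beta+\beta')$.
\end{proof}

We fix the constants
$$\kappa:=\frac\sigma{32V},\qquad
\delta:=\frac\kappa{20}\log\frac1\lambda,\qquad
A:=\lceil256/\delta^2\rceil.$$
They do not depend on $L$. We first dispose of rotation numbers with too many
large partial quotients. Consider the conditions
\begin{equation}\label{typical}
q_N\leq e^{8N},\qquad\prod_{1\leq n\leq N,\ a_n>A}a_n\leq e^{\delta N}.
\end{equation}

\begin{lemma}\label{quotients}
The set $K_1$ of those $t\in K$ for which \eqref{typical} fails for infinitely
many $N$ satisfies $\dim_HK_1<1$.
\end{lemma}

\begin{proof}
The integer part of $\alpha$ takes finitely many values. By Lemmas~\ref{plateau}
and \ref{energy}, the parameters with prescribed $a_1,\ldots,a_N$ are therefore
covered by a bounded number of intervals of length $Cq_N^{-2}$.

As $q_N\geq a_1\cdots a_N$, the sum of $q_N^{-7/4}$ over all tuples with
$q_N>e^{8N}$ is at most $e^{-2N}\zeta(3/2)^N$. This is summable in $N$. So the
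first condition fails infinitely often only on a set of dimension at most $7/8$.

With respect to Lebesgue measure, the conditional probability of $a_n=l$, given
$a_1,\ldots,a_{n-1}$, is at most $2/l^2$ \cite{Khin}. Hence the square root of
the product in \eqref{typical} has expectation at most
$(1+4/\sqrt A)^N\leq e^{\delta N/4}$. The second condition thus fails on a set
of $\alpha\in(0,1)$ of measure at most $e^{-\delta N/4}$. Each tuple corresponds
to an interval of length at least $1/(2q_N^2)$. So there are at most $2e^{16N}$
tuples that satisfy the first condition but not the second, and the sum of
$q_N^{-2}$ over them is at most $2e^{-\delta N/4}$. Lemma~\ref{cover} applies.
\end{proof}

Next we relate ties to exact coincidences. Fix $y\in Y$. We call $t'\in\R$ a
\textit{connection of length} $k\geq1$ if
\begin{equation}\label{connection}
F_{t'}^k(x(t'))-x'(t')=l
\end{equation}
for some $l\in\Z$, where $(x,x')$ is $(b,y)$ or $(y,b)$. The left-hand side is
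continuous and strictly increasing in $t'$. Hence each choice of $(x,x',k,l)$
gives at most one connection.

\begin{lemma}\label{ties}
Let $t\in K$, $y\in Y$, $m,r\geq0$ and $R\in\N$.
\\[1mm]
{\rm (a)} If $\|\theta_b+k\alpha-\theta_y\|\leq\eta_{m+r}$ and $|k|\geq q_m$,
then there is a connection of length $|k|$ within $C_1\lambda^r\tau_m$ of $t$.
\\[1mm]
{\rm (b)} There are at most $CR^2$ connections of length at most $Rq_m$ within
$c_1\tau_m$ of $t$.
\end{lemma}

\begin{proof}
(a) Take $(x,x')=(b,y)$ if $k>0$ and $(x,x')=(y,b)$ otherwise. For some
$l\in\Z$,
$$\bigl|\theta_x+|k|\alpha-\theta_{x'}-l\bigr|\leq\eta_{m+r}.$$
Let $t'=t+C_1\lambda^r\tau_m$. Lemma~\ref{motion}(a) and the monotonicity of
$x'$ give
$$F_{t'}^{|k|}(x(t'))\geq g(\theta_{x'}+l)=x'(t)+l\geq x'(t')+l.$$
The reverse inequalities hold at $t-C_1\lambda^r\tau_m$. The claim follows by
continuity.

(b) Suppose that \eqref{connection} holds with $|t'-t|\leq c_1\tau_m$ and
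$k\leq Rq_m$. As tracks are Lipschitz, $|x'(t')-x'(t)|\leq C\tau_m$. By
Lemma~\ref{geometry}(c), the point $g^{-1}(x'(t'))$ is then within $C\eta_{m-1}$
of $\theta_{x'}$. Together with Lemma~\ref{motion}(b), this gives
$$|\theta_x+k\alpha-\theta_{x'}-l|\leq(R+C)\,\eta_{m-1}.$$
As $k$ runs over $q_m$ consecutive integers and $l$ over $\Z$, the numbers
$k\alpha-l$ are $\eta_{m-1}$-separated. Hence there are at most $CR^2$ possible
pairs $(k,l)$.
\end{proof}

Thus a tie that lasts for $r$ levels confines the parameter to a fraction of
order $\lambda^r$ of its current scale. We now multiply these gains. Let $B_N$
be the set of $t\in K$ that satisfy \eqref{typical} and
$\tau_{2N}\geq e^{-48N}$. Let $B_N(y)$ be the set of $t\in B_N$ for which $y$ is
tied at $\kappa N$ or more of the levels $1,\ldots,N$.

\begin{lemma}\label{deviation}
The integer $L$ can be chosen so that the following holds for all large $N$ and
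all $y\in Y$: the $e^{-50N}$-neighborhood of $B_N(y)$ has Lebesgue measure at
most $Ce^{-\delta N}$.
\end{lemma}

\begin{proof}
The constants $C$ and $c$ in this proof do not depend on $L$ or $y$. We assume
$N\geq L$.

\smallskip

\textit{Step 1. Selecting ties.} Let $t\in B_N(y)$. For each level $n\leq N$ at
which $y$ is tied, choose a corresponding $k$ and define $m<n$ by
$q_m\leq|k|<q_{m+1}$. The intervals $[m,n+L]$ lie in $[0,2N]$ and cover at least
$\kappa N$ integers. A minimal subcover splits into two families of disjoint
intervals. Taking the family that covers more integers, we obtain disjoint
intervals $[m_i,m_i+r_i]$, $1\leq i\leq J$, in increasing order, with
\begin{equation}\label{blocks}
r_i>L,\qquad J\leq2N/L,\qquad\sum_{i=1}^Jr_i\geq\kappa N/4.
\end{equation}
By Lemma~\ref{ties}(a), for each $i$ there is a connection of length less than
$q_{m_i+1}$ within $C_1\lambda^{r_i}\tau_{m_i}$ of $t$.

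\smallskip

\textit{Step 2. Counting types.} Define integers $u_i,v_i,w_i$ by
$$2^{u_i}\leq q_{m_i}<2^{u_i+1},\qquad2^{v_i}\leq q_{m_i+1}<2^{v_i+1},\qquad
2^{-w_i}\leq\tau_{m_i}<2^{1-w_i}.$$
We call the five sequences $(m_i)$, $(m_i+r_i)$, $(u_i)$, $(v_i)$, $(w_i)$ the
\textit{type} of $t$. By Lemma~\ref{geometry}(c),
\begin{equation}\label{nested}
2^{-w_{i+1}}\leq C\lambda^{r_i}2^{-w_i}\quad(i<J),\qquad
e^{-48N}\leq\tau_{2N}\leq C\lambda^{r_J}2^{-w_J}.
\end{equation}
For large $L$, all five sequences are therefore non-decreasing. For large $N$,
their entries lie in a fixed set of $100N$ consecutive integers. Hence the
number of types is at most
$$\frac{2N}L\binom{102N}{\lfloor2N/L\rfloor}^5.$$
If $L$ is large, this is at most $e^{\delta N}$ for all large $N$.

\smallskip

\textit{Step 3. One tie.} Fix a type and an index $i$. Let $H$ be an interval of
length $\frac12c_12^{-w_i}$ that contains a point $t$ of this type. By Step~1,
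every point of this type in $H$ lies within $2C_1\lambda^{r_i}2^{-w_i}$ of a
connection of length less than $2^{v_i+1}$. If $4C_1\lambda^L\leq c_1$, all
these connections lie within $c_1\tau_{m_i}(t)$ of $t$. We apply
Lemma~\ref{ties}(b) at $t$ with $R=2^{v_i-u_i+1}$. It shows that the points of
this type in $H$ are covered by $C4^{v_i-u_i}$ intervals of length
$C\lambda^{r_i}2^{-w_i}$.

\smallskip

\textit{Step 4. All ties.} Cover $T$ by intervals of length
$\frac12c_12^{-w_1}$ and apply Step~3 to each of them. Cover each resulting
interval by intervals of length $\frac12c_12^{-w_2}$, and continue. By
\eqref{nested}, each new covering increases the total length by at most a
bounded factor. The same is true of the final passage to the
$e^{-50N}$-neighborhood. Thus the neighborhood of the points of one type has
measure at most
$$C^{J+1}\prod_{i=1}^J4^{v_i-u_i}\lambda^{r_i}.$$
At any point of this type we have $2^{v_i-u_i}\leq4a_{m_i+1}$, and the indices
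$m_i+1\leq N$ are distinct. By \eqref{typical} and \eqref{blocks}, the last
expression is at most
$$C\,(CA^2)^{2N/L}\,e^{2\delta N}\lambda^{\kappa N/4}
=C\,(CA^2)^{2N/L}\,e^{-3\delta N}.$$
We take $L$ so large that also $(CA^2)^{2/L}\leq e^\delta$. Summation over the
types finishes the proof.
\end{proof}

From now on, $L$ is the integer given by this lemma.

\begin{prop}\label{few}
Let $Z_N$ be the set of $t\in B_N$ for which fewer than half of the levels
$1,\ldots,N$ are Boshernitzan levels. The set $K_2$ of points that belong to
infinitely many $Z_N$ satisfies $\dim_HK_2<1$.
\end{prop}

\begin{proof}
Let $t\in Z_N$, and let $n(y)\leq N$ be the number of levels among
$1,\ldots,N$ at which $y$ is tied. Then $\int n(y)\,d\nu\geq\sigma N/16$, and
hence
$$\nu\{y:t\in B_N(y)\}\geq\frac\sigma{16}-\kappa V=\frac\sigma{32}.$$
Partition $\R$ into intervals of length $e^{-50N}$. From each interval that
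meets $Z_N$, choose one point of $Z_N$. For fixed $y$, the intervals whose
chosen point belongs to $B_N(y)$ have total length at most $Ce^{-\delta N}$ by
Lemma~\ref{deviation}. Integrating over $y$, we see that the intervals that meet
$Z_N$ have total length at most $(32V/\sigma)\,Ce^{-\delta N}$. Their number is
$O(e^{50N})$, so Lemma~\ref{cover} applies.
\end{proof}

\section{Completeness of the Staircase}\label{Proof}

We now combine the two steps.

\begin{proof}[Proof of Theorem \ref{general}.]
Let $a$ be given by Proposition~\ref{growth}. Let $K_3$ be the set of $t\in K$
with $\tau_N\leq q_N^{-2-a}$ for infinitely many $N$. By Lemma~\ref{plateau},
such a $t$ lies within $C_1q^{-2-a}$ of $\partial(p/q)$ for infinitely many
$p/q$. For each $q$, only $O(q)$ values of $p$ occur. As
$\sum_qq^{1-(2+a)s}$ converges for $s>2/(2+a)$, we have
$\dim_HK_3\leq2/(2+a)$.

Let $t\in K\setminus(K_1\cup K_3)$. For all large $N$, \eqref{typical} holds and
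$$\tau_{2N}>q_{2N}^{-3}\geq e^{-48N},$$
so that $t\in B_N$. As $\tau_N>q_N^{-2-a}$ for all large $N$,
Proposition~\ref{growth} shows that $t\in Z_N$ for all large $N$. Thus
$K=K_1\cup K_2\cup K_3$. The theorem follows from Lemma~\ref{quotients} and
Proposition~\ref{few}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}.]
Put $F_t=f+t$ on $T=[0,1]$. Let $m_t$ be Lebesgue measure and let $\varphi_t$ be
the right-continuous version of $\log f'$. Take $Y=[0,1)$ and $y(t)=y$. Let
$\nu$ be the total variation measure of the derivative of $\log f'$, and let $b$
be a break. Then (F1)--(F4) hold, and Theorem~\ref{general} applies.
\end{proof}

For the applications we note a convenient way to check
Definition~\ref{family}.

\begin{remark}\label{finite}{\rm
Suppose that the derivative of $\varphi_t$ consists of a uniformly bounded
density and of bounded jumps along finitely many curves $y(t)$. Then (F3) holds
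if we take for $Y$ these curves, as atoms, together with the constant curves,
weighted by a multiple of Lebesgue measure. Condition (F4) holds if one of the
finitely many curves is disjoint from the others and carries a jump that is
bounded away from zero.}
\end{remark}

\section{Piecewise Affine Maps and Dilation Tori}\label{Affine}

In this section we prove Theorems~\ref{affine} and \ref{tori}. We begin with an
observation that leads from rational rotation number to the Morse--Smale
property.

\begin{lemma}\label{MS}
Let $(F_t)$ satisfy {\rm (F1)}, and let each $F_t$ be piecewise affine. Suppose
that there are finitely many tracks such that, for each $t$, every break of
$F_t$ lies on the orbit of one of them. Then $F_t$ is Morse--Smale for all but
countably many $t$ with $\rot(F_t)\in\Q$.
\end{lemma}

\begin{proof}
Let $x$ be one of these tracks or a rational constant. For each $p$ and $q$, the
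equation $F_t^q(x(t))=x(t)+p$ has at most one solution. Discard these countably
many parameters. For the others, no break and no rational point is periodic.
Then $F_t^q$ is affine near each point of period $q$. Its slope is not one,
since otherwise a whole interval would consist of periodic points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{affine}.]
The first statement follows from Theorem~\ref{main} and Lemma~\ref{MS}. A map
with $d$ breaks is determined by the breaks $x_1,\ldots,x_d$ and the values
$f(x_1),\ldots,f(x_d)$, and Lebesgue measure refers to these coordinates. In
them, the families $f+t$ are parallel lines. The second statement follows from
Fubini's theorem.
\end{proof}

A dilation torus is a torus obtained from finitely many polygons by gluing
parallel sides with maps $z\mapsto\rho z+\xi$, $\rho>0$. By the Gauss--Bonnet
formula, the total angle at each vertex is $2\pi$. A vertex is called singular
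if the product of the factors $\rho$ around it differs from one. Each direction
defines an oriented foliation by straight lines. Topologically, this foliation
is regular at the vertices as well.

\begin{proof}[Proof of Theorem \ref{tori}.]
Only countably many directions contain a segment that joins singular points. Let
$t_0$ be the angle of another direction, and suppose that it has no closed leaf.
By recurrence, there is a smooth simple closed transversal that avoids the
vertices. Its complement is an annulus, so every leaf returns to it by the
Poincar\'e--Bendixson theorem. The return map $F_t$ is therefore a circle
homeomorphism for all angles $t$ in a small compact neighborhood $T$ of $t_0$.

Away from the leaves through singular points, $F_t$ is a parallel projection
between smooth arcs in a developed chart. Hence $\log F_t'$ has a bounded
derivative there. Moreover, $\partial_tF_t$ is comparable with the developed
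length of the leaf, once the transversal is suitably oriented. This length is
bounded above and below.

For a singular point, let $y(t)$ be the first point of the transversal on its
backward leaf. Then $F_t(y(t))$ is the first such point on its forward leaf. As
the direction turns, $y(t)$ decreases and $F_t(y(t))$ increases, both at a speed
bounded away from zero. Up to sign, the jump of $\log F_t'$ at $y(t)$ is the
logarithm of the dilation factor around the singular point. By the choice of
$t_0$, the curves $y(t)$ are disjoint if $T$ is small.

By Remark~\ref{finite}, Theorem~\ref{general} applies, with $m_t$ equal to
Lebesgue measure. Thus almost every direction in $T$ has a closed leaf.
Countably many such intervals cover all the angles $t_0$ under consideration,
and the theorem follows.
\end{proof}

\section{Application to Internal Waves}\label{Application}

In this section we show that the chess billiard maps of a convex polygon form
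monotone families with a break.

Parametrize $\partial\Omega$ counterclockwise by arc length, scaled to total
length one. Suppose that no side has slope $\pm t$. Then $\gamma_t^\pm$ is an
orientation-reversing, piecewise affine involution. It preserves the linear
function $\ell_t^\pm(z)=z_2\mp tz_1$, and its fixed points are the two vertices
at which $\ell_t^\pm$ is extremal. We call these vertices
\textit{characteristic}.

On a side with unit direction $(e_1,e_2)$, put
$$w^\pm:=|e_2\mp te_1|,\qquad\chi:=\log(w^+/w^-).$$
Then $\gamma_t^\pm$ preserves the measure $w^\pm dx$. Let $j_v=j_v(t)$ be the
jump of $\chi$ at the vertex $v$.

\begin{lemma}\label{corner}
If $\Omega$ is not a rectangle with horizontal and vertical sides, then there is
a vertex $b$ such that $j_b(t)=0$ for at most one $t>0$.
\end{lemma}

\begin{proof}
Let $e$ and $e'$ be the directions of the two sides at $v$. They are not
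parallel, so the equation $j_v=0$ reduces to $e_2e_2'=t^2e_1e_1'$. This has more
than one positive solution only if one side is horizontal and the other is
vertical. If this happens at every vertex, then $\Omega$ is a rectangle of the
excluded kind.
\end{proof}

\begin{proof}[Proof of Theorem \ref{waves}.]
Let $b$ be given by Lemma~\ref{corner}. Remove the finitely many $t$ for which
$j_b(t)=0$ or two vertices lie on a line of slope $\pm t$. It suffices to treat
a compact interval $T$ in the remaining set. The characteristic vertices do not
change on $T$. If one of them is fixed by both involutions, then it is fixed by
$F_t:=\gamma_t^+\circ\gamma_t^-$, and we are done. So assume that there is no
such vertex.

As $t$ increases, the point $\gamma_t^+(x)$ moves counterclockwise and
$\gamma_t^-(x)$ moves clockwise. Differentiating
$\ell_t^\pm(\gamma_t^\pm(x))=\ell_t^\pm(x)$, we see that the speeds are
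comparable with the lengths of the corresponding chords. As $\gamma_t^+$
reverses orientation, $\partial_tF_t(x)$ is comparable with the sum of the
lengths of the two chords from $x$ to $F_t(x)$. This sum is bounded away from
zero by our assumption. Hence the first condition in (F1) holds.

If $v$ is a vertex that is not characteristic, then $y(t):=\gamma_t^-(v)$ is
decreasing, and $F_t(y(t))=\gamma_t^+(v)$ increases at a speed bounded away from
zero. So these curves satisfy the other conditions in (F1), as do the constant
curves.

With respect to the measure $w^+dx$, the logarithm of the derivative of $F_t$ is
$\chi\circ\gamma_t^--\chi$. For each vertex $v$, this step function has a jump
$-j_v$ at $v$ and a jump $-j_v$ at $\gamma_t^-(v)$. If $v$ is fixed by
$\gamma_t^-$, the two points coincide. If $v$ is fixed by $\gamma_t^+$, the
second point is $F_t^{-1}(v)$, and we move its jump to $v$ as follows.

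Let $u_t$ be the periodic function of mean zero and constant slope that has the
jump $j_v$ at each of the two vertices $v$ fixed by $\gamma_t^+$. Put
$$dm_t:=e^{u_t}w^+dx,\qquad
\varphi_t:=\chi\circ\gamma_t^--\chi+u_t\circ F_t-u_t.$$
Then (F2) holds. The function $\varphi_t$ has the jump $-2j_v$ at each
characteristic vertex $v$. For every other vertex $v$, it has the jump $-j_v$ at
$v$ and at $\gamma_t^-(v)$. Elsewhere its derivative is bounded.

By the choice of $T$, none of the other jump curves meets $b$, and $j_b$ is
bounded away from zero. By Remark~\ref{finite}, the maps $F_t$ form a monotone
family with a break. Theorem~\ref{general} shows that $\rot(F_t)$ is rational
for almost every $t\in T$.

Finally, each break of $F_t$ is of the form $v$, $\gamma_t^-(v)$ or
$F_t^{-1}(v)$ for a vertex $v$. It therefore lies on the orbit of one of the
jump curves listed above, and Lemma~\ref{MS} completes the proof.
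\end{proof}

\end{document}
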